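\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{FlatLem}{Flat Lemma}
\newtheorem*{ChartLem}{Chart Lemma}
\newtheorem*{LinLem}{Linearisation Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\XX}{\mathbf X}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathbf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cat}{\textup{CAT(0)}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cone}{Cone}

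\begin{document}

\title{A uniform growth gap for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every limit of subgroups of a \cat\ group is virtually abelian or has exponential growth. It follows that for every subexponential function $f$ there is a radius $N$ such that any finite subset whose balls are bounded by $f$ up to radius $N$ generates a virtually abelian group. For finite-dimensional spaces, $N$ depends only on $f$ and the dimension. The underlying result holds for arbitrary actions on finite-dimensional \cat\ spaces, and also applies to discrete groups of isometries of Hadamard manifolds of bounded curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Tits Alternative and limits of \cat\ groups}

A \textbf{\cat\ group} is a group acting properly and cocompactly on a proper \cat\ space. For cube complexes, Caprace and Sageev \cite{CS} established the Rank Rigidity Conjecture and obtained from their methods a geometric proof of the Tits Alternative. For general \cat\ groups the available substitute is a theorem of Adams and Ballmann \cite{AB}: every amenable subgroup is virtually abelian. In particular, no subgroup has intermediate growth.

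That theorem is not uniform. It leaves open whether a finite subset of a \cat\ group can imitate the generators of a group of intermediate growth up to an arbitrarily large radius. Such imitation lies behind the examples of non-uniform exponential growth of Sauer and Schesler \cite{SS}. Our purpose is to rule it out in non-positive curvature, in every dimension and every rank.

A \textbf{marked group} is a group with an ordered finite generating set. A sequence $G_n$ of groups marked by $m$ generators \textbf{converges} to $G$ if, for each word $w$ in $m$ letters and all large $n$, the word $w$ is trivial in $G_n$ exactly when it is trivial in $G$. Free subsemigroups are always understood to have rank two.

\begin{thmintro}[Alternative for limit groups]\label{thm:A}
Let $\Gamma$ be a \cat\ group and let $G$ be a limit of marked subgroups of $\Gamma$. Then $G$ is virtually abelian, or contains a free subsemigroup, or is non-amenable. In particular, $G$ is virtually abelian or has exponential growth.
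\end{thmintro}

In contrast with the theorem of Adams and Ballmann, the second case cannot be omitted; see Remark~\ref{rem:LM}.

There is a companion statement in which the spaces may vary and the actions are arbitrary. A group generated by a finite set $S$ of isometries has \textbf{almost fixed points} if $\inf_x\max_{s\in S}d(x,sx)=0$.

\begin{thmintro}[Arbitrary actions in bounded dimension]\label{thm:B}
Let $G_n$ be marked groups converging to an amenable group without free subsemigroups, for instance to a group of subexponential growth. Assume that each $G_n$ acts by isometries on a complete \cat\ space of dimension at most $d$. Then for all large $n$ there is a finitely generated normal subgroup of $G_n$ which has almost fixed points and whose quotient is virtually nilpotent.
\end{thmintro}

The spaces need not be locally compact or geodesically complete, and nothing is assumed about torsion or stabilisers. The bound on the dimension is necessary: Grigorchuk's group is a limit of groups commensurable with products of more and more non-abelian free groups \cite{GH}.

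\subsection{Proof ingredients}

The usual way to study a sequence of actions is to rescale and pass to a limit. For amenable groups in finite dimension this produces an invariant flat, hence a virtually solvable quotient. This is the approach of Izeki--Karlsson \cite{IK} and Hou--Izeki--Ji--Karlsson--Wu \cite{HIJKW}, building on Caprace--Lytchak \cite{CL}. We record the form we need as the \emph{Flat Lemma}.

The kernel of the action on the flat acts at a smaller scale, where the argument can be repeated. The main difficulty is to show that this process stops. The dimension does not drop by itself, since successive kernels may translate in the same directions. Two generic elements of $\mathrm{PSL}_2(\RR)$ very close to the identity already show this behaviour.

We prove that this example is typical. Suppose that the process never stops. The \emph{Chart Lemma} then provides a piece of manifold which the deep kernels preserve, up to an error smaller than all the scales involved. On that piece, the \cat\ quadrilateral inequality gives a commutator estimate like the one valid in Lie groups. The \emph{Linearisation Lemma} turns this estimate into an exact adjoint representation over a non-archimedean field, and Tits' theorem for linear groups yields a contradiction. To make all this work at one base point, we minimise a weighted sum of the logarithms of the displacements of all the kernels.

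The charts are related to Kleiner's barycentric simplices \cite{Kl} and to the strainers of Lytchak and Nagano \cite{LN}. The passage from a commutator estimate to an adjoint representation is modelled on the solution of Hilbert's fifth problem, as presented in \cite{Tao}.

\subsection{The growth gap}

For a finite subset $S$ of a group, let $\gamma_S(n)$ be the number of elements of length at most $n$ in $S\cup S\inv$. A function $f\colon\NN\to[1,\infty)$ is \textbf{subexponential} if $\log f(n)=o(n)$.

\begin{corintro}[Growth gap]\label{cor:C}
Let $\Gamma$ be a \cat\ group and $f$ be a subexponential function. There is an integer $N$ such that every finite set $S\subset\Gamma$ satisfying $\gamma_S(n)\le f(n)$ for all $n\le N$ generates a virtually abelian group.

If $\Gamma$ acts properly and cocompactly on a proper \cat\ space of dimension at most $d$, then $N$ can be chosen to depend only on $f$ and $d$.
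\end{corintro}

\begin{proof}
Take counterexamples $S_N$ for all $N$. Since $|S_N|\le f(1)$, a subsequence of the marked groups $\langle S_N\rangle$ converges to a group $G$. Its growth is bounded by $f$.

For fixed $\Gamma$, Theorem~\ref{thm:A} shows that $G$ is virtually abelian. So $G$ is finitely presented, and almost all terms of the subsequence are quotients of $G$. This is a contradiction.

For the second assertion, the groups $\Gamma$ vary with $N$ and we use Theorem~\ref{thm:B}. In a proper cocompact action, a finitely generated subgroup with almost fixed points is finite. Indeed, after conjugation the almost fixed points converge and the generators are constant along a subsequence, so that they fix the limit. Thus almost all terms are finite-by-(virtually nilpotent), hence virtually abelian by \cite{AB}.
\end{proof}

In arbitrary groups, statements of this kind (with a virtually nilpotent conclusion) are known for polynomial and slightly faster functions $f$, by Shalom--Tao \cite{ST} and Breuillard--Green--Tao \cite{BGT}. Corollary~\ref{cor:C} covers the whole subexponential range.

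\subsection{Hadamard manifolds}

Corollary~\ref{cor:C} applies to fundamental groups of closed non-positively curved manifolds, with a radius depending only on $f$ and the dimension. Compactness can be replaced by a lower curvature bound.

\begin{corintro}\label{cor:D}
For every $d$ and every subexponential function $f$ there is an integer $N$ with the following property. Let $S$ be a finite set generating a discrete group of isometries of a Hadamard $d$-manifold with sectional curvature in $[-1,0]$. If $\gamma_S(n)\le f(n)$ for all $n\le N$, then $\langle S\rangle$ is virtually nilpotent.
\end{corintro}

\subsection{Relation to uniform exponential growth}

These results do not settle the Rank Rigidity Conjecture or the Tits Alternative for \cat\ groups. They also fall short of uniform exponential growth, which asks for a lower bound on $\lim_n\gamma_S(n)^{1/n}$. Our bounds concern balls of bounded radius. Uniform exponential growth of subgroups would imply Corollary~\ref{cor:C} for a given $\Gamma$. It is known for linear groups \cite{EMO}, in pinched negative curvature \cite{BCG}, for hyperbolic spaces with bounded packing \cite{BF}, and for free actions on square complexes \cite{KS}.

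\bigskip
Section~\ref{sec:prel} contains preliminaries and the Flat Lemma. The Chart Lemma and the Linearisation Lemma are proved in Sections~\ref{sec:chart} and~\ref{sec:lin}. They are combined in Section~\ref{sec:main} into a single statement about actions on ultraproducts, from which the remaining results are derived in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

\subsection{\cat\ spaces}

All \cat\ spaces are complete, and \cite{BH} is our general reference. \textbf{Dimension} means geometric dimension, which is the supremum of the topological dimensions of compact subsets \cite[Theorem~A]{Kl}. We use the following facts.
\begin{itemize}
\item A bound on the dimension passes to closed convex subsets and to ultralimits, and $\dim(\RR\times Y)=\dim Y+1$; see \cite{Kl}, \cite[\S2.1]{CL}.
\item The asymptotic cones of a proper cocompact \cat\ space have bounded dimension \cite[Theorem~C]{Kl}.
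\item Any four points satisfy the quadrilateral inequality (see \cite{BN})
\begin{equation}\label{eq:quad}
\big|d(p,y)^2-d(p,y')^2-d(p',y)^2+d(p',y')^2\big|\le 2\,d(p,p')\,d(y,y').
\end{equation}
\end{itemize}
For a finite set $S$ of isometries we put $L(S,y)=\max_{s\in S}d(y,sy)$. This is a convex function of $y$.

\subsection{Ultraproducts}

Fix a non-principal ultrafilter $\omega$ on $\NN$, and let ${}^*\RR$ be the ultrapower of $\RR$. An \textbf{internal} object (set, space, isometry, finite product) is one represented by a sequence of ordinary objects. The words \textbf{real} and \textbf{standard} refer to elements of $\RR$ and $\NN$.

Theorems about ordinary objects hold for internal ones, since they hold term by term. In particular, a non-empty bounded internal subset of ${}^*\RR$ has a supremum. We also use \textbf{saturation}: a decreasing sequence of non-empty internal sets has non-empty intersection. It implies that an internal property of all standard integers holds for all integers up to some infinite one.

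For $a,b\ge0$ in ${}^*\RR$ we write $a\lesssim b$ if $a\le Cb$ for some real $C$, and $a\gg b$ otherwise. Let $\XX$ be an internal \cat\ space, $x\in\XX$ and $\lambda>0$. The points $y$ with $d(x,y)\lesssim\lambda$, with the standard part of $d/\lambda$ as pseudo-distance, define an ordinary \cat\ space $\Cone(x,\lambda)$. It is the usual rescaled ultralimit.

\subsection{Groups without free subsemigroups}

Let $G$ be a finitely generated group without free subsemigroups. Let $\cN$ be the set of normal subgroups $K$ of $G$ such that $G/K$ is virtually nilpotent.

\begin{lem}\label{lem:N}
The set $\cN$ is countable and closed under finite intersections, and its members are finitely generated. If $K\in\cN$ and $K'$ is a normal subgroup of $K$ with $K/K'$ virtually solvable, then $K'$ contains a member of $\cN$.
\end{lem}

\begin{proof}
In a finitely generated group without free subsemigroups, normal subgroups with cyclic quotient are finitely generated \cite{LMR}. By induction, so are normal subgroups with virtually polycyclic quotient. This gives the first assertion.

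For suitable $n$ and $c$, the group $K'$ contains the $c$-th derived subgroup $K''$ of the intersection of all subgroups of index at most $n$ in $K$. The group $K''$ is normal in $G$ and $G/K''$ is virtually solvable. A finitely generated virtually solvable group without free subsemigroups is virtually nilpotent \cite{Ro}, so $K''\in\cN$.
\end{proof}

\begin{lem}\label{lem:linear}
Let $K\in\cN$ have a finite symmetric generating set $S$, and let $D\ge1$. There are $W(K)\in\cN$ contained in $K$ and an integer $\ell$ such that the following hold for every field $\kk$ of characteristic $0$.
\begin{enumerate}[(i)]
\item Every homomorphism $K\to\GL_D(\kk)$ is trivial on $W(K)$.
\item Every map $S\to\GL_D(\kk)$ satisfying the relations of $K$ of length at most $\ell$ extends to a homomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
The image of a homomorphism as in (i) is virtually solvable by \cite{Ti}. It therefore has a solvable subgroup whose index and derived length are bounded in terms of $D$, by the theorems of Platonov and Zassenhaus \cite[Chapters~3 and~10]{We}. So we can take for $W(K)$ a subgroup $K''$ as in the previous proof.

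The relations of $K$ are polynomial equations over $\mathbf Q$ in the entries of the images of $S$. Hence (ii) follows from Hilbert's basis theorem.
\end{proof}

\begin{lem}\label{lem:transfer}
Assume that $G_n$ converges to $G$, and let $K\in\cN$. Fix finitely many words generating $K$, and let $K^{(n)}\le G_n$ be generated by the same words. For all large $n$, the subgroup $K^{(n)}$ is normal and $G_n/K^{(n)}$ is a quotient of $G/K$.
\end{lem}

\begin{proof}
The group $G/K$ is finitely presented. So both assertions follow from finitely many relations of $G$.
\end{proof}

\subsection{Amenable actions}

The reduction of dimension in the next proof appears in \cite[\S2.1]{HIJKW}.

\begin{FlatLem}
Let $K=\langle S\rangle$ be a finitely generated amenable group acting on a finite-dimensional \cat\ space $Y$. There are a normal subgroup $K'$ with $K/K'$ virtually solvable and a real number $B$ with the following property. For every finite set $T\subset K'$ and every $\eta>0$, there is $y\in Y$ with $L(S,y)\le B$ and $L(T,y)\le\eta$.
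\end{FlatLem}

\begin{proof}
We use induction on $\dim Y$. By \cite[Theorem~1.6]{CL}, an amenable group acting on a finite-dimensional \cat\ space preserves a flat (possibly a point) or fixes a point at infinity. In the first case let $K'$ be the kernel of the action on the flat. The quotient is amenable and linear, hence virtually solvable.

In the second case, let $c$ be a ray towards the fixed point. Displacements are bounded along $c$, so $K$ acts on the ultralimit of $(Y,c(n))$. It preserves the parallel set $\RR\times Y'$ of the limit line and acts on $\RR$ by translations. Since $\dim Y'<\dim Y$, the lemma holds for $Y'$. Intersecting the resulting subgroup with $[K,K]$, we see that it holds for $\RR\times Y'$. It then holds for $Y$, because finitely many displacements at a point of the ultralimit are approximated by those at points of $Y$.
\end{proof}

\section{The Chart Lemma}\label{sec:chart}

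A \textbf{$(j,\delta)$-cube of size $\rho>0$} in a \cat\ space $X$ is a continuous map $\varphi\colon[-1,1]^j\to X$ such that
\[
\big|d(\varphi(u),\varphi(u'))-\rho|u-u'|\big|\le\delta\rho\qquad\text{for all }u,u'.
\]

\begin{remark}\label{rem:lift}
Suppose that an ultralimit of \cat\ spaces $X_n$ contains an isometric copy of $[-\rho,\rho]^j$, and let $\delta>0$. Then $\omega$-almost every $X_n$ contains a $(j,\delta)$-cube of size $\rho$. To see this, lift the vertices of a fine grid and extend by geodesic interpolation, one coordinate at a time.
\end{remark}

Let $\varphi$ be a $(j,\delta)$-cube of size $1$, and let $\ee_1,\dots,\ee_j$ be the canonical basis of $\RR^j$. For $u\in Q=[-\frac12,\frac12]^j$, let $b(u)$ be the barycentre of the $2j$ points $\varphi(u\pm\frac12\ee_a)$. The map $b$ is continuous. With $\kappa=1/20$, we set
\[
U=b(Q),\qquad q_0=b(0),\qquad q_a=b(\kappa\ee_a),\qquad U_\sigma=\{y\in U: d(y,q_0)\le\sigma\}.
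\]
Finally we put $f_a=d(q_a,\cdot)^2$ and define coordinates $c\colon X\to\RR^j$ by
\[
c_a=(f_0-f_a+\kappa^2)/2\kappa\qquad(1\le a\le j).
\]
For the identity map of the Euclidean cube, both $b$ and $c$ are the identity.

\begin{ChartLem}
For all $j\ge1$ and $\delta_0>0$ there is $\delta>0$ with the following property. Let $\varphi$ be a $(j,\delta)$-cube of size $1$ in a \cat\ space, and let $g$ be an isometry moving each point of its image by at most $\delta$. Let $C$ be a closed convex set containing the images of $\varphi$ and $g\varphi$. Assume that every $(j+1,\delta_0)$-cube in $C$ has size at most $e$, where $e\ge0$. Then all $q_a$ lie in $U_{1/10}$, and
\begin{enumerate}[(i)]
\item $d(y,y')\le2|c(y)-c(y')|+3e$ for all $y\in U$ and $y'\in U\cup gU$;
\item $d(gy,U)\le3e$ for all $y\in U_{1/4}$.
\end{enumerate}
\end{ChartLem}

\begin{proof}
Consider a sequence of counterexamples with $\delta\to0$. We omit the index, and take all limits along $\omega$.

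In the ultralimit, $\varphi$ and $g\varphi$ become the same isometric embedding of $[-1,1]^j$, and its image is convex. Hence $b$ and $gb$ converge uniformly to this embedding, while $c\circ b$ and $c\circ gb$ converge uniformly to the identity of $Q$. So $q_a\in U_{1/10}$ almost always. By Brouwer's theorem $c(U)$ contains $[-\frac13,\frac13]^j$, which in turn contains $c(gU_{1/4})$. Thus (ii) follows from (i).

We may therefore assume that (i) fails for points $y,y'$, and we put $s=d(y,y')$. Then $s>3e$ and $|c(y)-c(y')|<s/2$. In the unscaled limit $c$ is an isometry on the cube, so $s\to0$, and $y,y'$ converge to the same point $u\in Q$. Let $Y$ be the ultralimit of the spaces $(C,d/s)$ based at $y$. We keep the names $y,y'$ for the corresponding points of $Y$, which are at distance $1$.

\medskip\noindent\emph{Lines through $y$ and $y'$.}
Let $p_a^\pm$ be the $2j$ points of which $y$ is the barycentre. The first variation formula in the direction of $p_a^+$ gives
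\[
\sum_{i,\pm}d(y,p_i^\pm)\cos\angle_y(p_i^\pm,p_a^+)\le0 .
\]
The distances tend to $\frac12$. For $i\ne a$ the angles are at most $\pi/2+o(1)$, by comparison. Hence $\angle_y(p_a^-,p_a^+)\to\pi$. So the segments $[y,p_a^\pm]$ converge to two rays which form a line $\ell_a$ in $Y$.

The same argument gives lines $\ell'_a$ through $y'$. The points defining $y'$ are at distance $o(1)$ from the points $p_a^\pm$. By convexity of the metric, $\ell'_a$ is parallel to $\ell_a$.

\medskip\noindent\emph{Busemann functions.}
Let $q$ be a sequence of points of $C$ converging, in the unscaled limit, to a point $z\neq u$ of the Euclidean cube. Put $\nu=(z-u)/|z-u|$. The functions $(d(q,\cdot)-d(q,y))/s$ converge to a function $h_q$ on $Y$. This is the Busemann function of the limit of the segments $[y,q]$, by \cite[II.8.22]{BH}. Comparison in the triangles $(y,q,p_a^\pm)$ gives $h_q(\ell_a(t))\le-\nu_at$ for all $t\in\RR$, with equality at $t=0$. By convexity,
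\begin{equation}\label{eq:bus}
h_q(\ell_a(t))=-\nu_at .
\end{equation}

In particular, the two Busemann functions of $\ell_1$ are constant along $\ell_a$ for $a\neq1$, and hence along every line parallel to $\ell_a$. Their sum is minimal exactly on the parallel set $\RR\times Y_1$ of $\ell_1$. So the lines $\ell_a,\ell'_a$ with $a\ne1$ lie in slices $\{t\}\times Y_1$. Repeating the argument in $Y_1$, we obtain a convex subset $\RR^j\times Z$ of $Y$ in which $y=(0,w)$, $y'=(\zeta,w')$, and the $\ell_a$ are the coordinate axes of $\RR^j\times\{w\}$.

By \eqref{eq:bus} and convexity, $h_q(\xi,w)=-\langle\nu,\xi\rangle$ for all $\xi\in\RR^j$. Compare $y'$ with the points $(\pm T\nu,w)$ and let $T\to\infty$. Since $h_q$ is $1$-Lipschitz and $|\nu|=1$, this gives $h_q(y')=-\langle\nu,\zeta\rangle$. It follows that
\[
\big(d(q,y')^2-d(q,y)^2\big)/s\longrightarrow2\langle u-z,\zeta\rangle .
\]
This also holds when $z=u$, since the left side then tends to $0$.

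\medskip\noindent\emph{Conclusion.}
Applying this to $q_0,\dots,q_j$, we get $(c(y')-c(y))/s\to\zeta$. So $|\zeta|\le\frac12$ and $d(w,w')\ge\sqrt3/2$. Thus $Y$ contains an isometric copy of $[-\frac13,\frac13]^{j+1}$. By Remark~\ref{rem:lift}, almost every $C$ contains a $(j+1,\delta_0)$-cube of size $s/3>e$, a contradiction.
\end{proof}

\section{The Linearisation Lemma}\label{sec:lin}

In this section $\XX$ is an internal \cat\ space, $U\subset\XX$ is an internally compact set of diameter $\lesssim1$, and $e>0$ is infinitesimal. We are given points $q_0,\dots,q_j\in U_{1/10}$, where $U_\sigma$ and $f_a$ are defined as above. We assume that
\begin{equation}\label{eq:chart}
d(y,y')\lesssim\max_a|f_a(y)-f_a(y')|+e\qquad\text{for all }y,y'\in U,
\end{equation}
with a uniform real constant. All isometries are internal.

\subsection{Basic estimates}

For an isometry $g$ and $\frac1{10}\le\sigma\le\frac14$, we define
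\begin{gather*}
\|g\|=\max_a d(gq_a,q_a),\qquad v(g)=\big(f_a(gq_b)-f_a(q_b)\big)_{0\le a,b\le j},\\
D_\sigma(g)=\sup_{y\in U_\sigma}d(gy,y),\qquad
\err_\sigma(g)=e+\sup_{y\in U_\sigma}\max\big(d(gy,U),d(g\inv y,U)\big).
\end{gather*}
The norm $\|\cdot\|$ is symmetric and subadditive. We measure $v(g)$ in the supremum norm.

\begin{lem}\label{lem:est}
For isometries of norm at most $1$ the following hold, with uniform real constants.
\begin{enumerate}[(i)]
\item $|v(g)|\lesssim\|g\|$ and $\big|v(g_1\cdots g_n)-\sum v(g_i)\big|\le\big(\sum\|g_i\|\big)^2$. In particular $|v(g)+v(g\inv)|\le4\|g\|^2$.
\item $\|g\|\lesssim|v(g)|+\err_\sigma(g)$ and $D_\sigma(g)\lesssim\|g\|+\err_\sigma(g)$.
\item There is a real $c_*>0$ with the following property. Let $\sigma'<\sigma$ and $g=g_1\cdots g_n$, where $\sum(\|g_i\|+\err_\sigma(g_i))\le c_*(\sigma-\sigma')$. Then $\err_{\sigma'}(g)\le\sum\err_\sigma(g_i)$, and $gU_{\sigma'}$ lies within this distance of $U_\sigma$. Moreover, for any product $g'=g'_1\cdots g'_n$ we have
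\[
D_{\sigma'}(g\inv g')\le\sum\big(2\err_\sigma(g_i)+D_\sigma(g_i\inv g'_i)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first bound is clear. The $(a,b)$-entry of $v(gh)-v(g)$ is
\[
d(g\inv q_a,hq_b)^2-d(g\inv q_a,q_b)^2 .
\]
By \eqref{eq:quad}, it differs from the $(a,b)$-entry of $v(h)$ by at most $2\|g\|\|h\|$. Now use induction on $n$.

(ii) Let $y\in U_\sigma$ and let $y'$ be a point of $U$ nearest to $gy$. Applying \eqref{eq:chart} to $y,y'$ gives
\[
d(gy,y)\lesssim\max_a|f_a(gy)-f_a(y)|+\err_\sigma(g).
\]
For $y=q_b$ the maximum is at most $|v(g)|$. For any $y$ it is $\lesssim\|g\|$, because $f_a(gy)=d(g\inv q_a,y)^2$.

(iii) Given $y_n\in U_{\sigma'}$, let $y_{i-1}$ be a point of $U$ nearest to $g_iy_i$, for $i=n,\dots,1$. As long as $y_i\in U_\sigma$, we have $d(y_{i-1},y_i)\le2D_\sigma(g_i)$. By (ii), all $y_i$ stay in $U_\sigma$ if $c_*$ is small. Summing the errors along this sequence, we obtain
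\[
d(gy_n,y_0)\le\sum(\err_\sigma(g_i)-e),\qquad
d(g'y_n,y_0)\le\sum\big(\err_\sigma(g_i)+D_\sigma(g_i\inv g_i')\big).
\]
The first bound also applies to $g\inv$, and the assertions follow.
\end{proof}

\subsection{The adjoint representation}

For $\rho>0$, let $\cG(\rho)$ be the set of isometries $g$ with $\|g\|\le\rho$ and $\err_{1/4}(g)\le4e$. It is closed under inversion.

\begin{LinLem}
Let $I$ be a convex additive subgroup of ${}^*\RR$ which consists of infinitesimals and contains $e$. Assume that $a^2\in I$ implies $a\in I$. Then there are a positive $\rho\notin I$, a vector space $V$ of dimension at most $(j+1)^2$ over a field of characteristic $0$, and a map $T\colon\cG(\rho)\to\GL(V)$ such that:
\begin{enumerate}[(i)]
\item $T_{gh}=T_gT_h$ whenever $g,h,gh\in\cG(\rho)$;
\item if $T_g=1$, then $d(ghq_0,hgq_0)\in I$ for all $h\in\cG(\rho)$.
\end{enumerate}
\end{LinLem}

\begin{proof}
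By hypothesis, the complement of $I$ is closed under products, and the positive part of $I$ is closed under square roots. Hence $\cO=\{0\}\cup\{a\neq0:1/a\notin I\}$ is a ring with maximal ideal $I$. The field $\kk=\cO/I$ contains $\RR$. Square brackets denote reduction modulo $I$.

Call an isometry $k$ \textbf{$\sigma$-tiny} if $\|k\|\in I$ and $\err_\sigma(k)\in\|k\|I$. Such an element has positive norm and a \textbf{direction}
\[
\bar v(k)=\big[v(k)/\|k\|\big]\in\kk^{(j+1)^2}.
\]
Let $V_\sigma$ be the span of the directions of all $\sigma$-tiny isometries. These spaces decrease with $\sigma$. So there are real numbers $\sigma_i=\sigma_0+i\tau$ in $[\frac1{10},\frac14]$, with $0\le i\le4$ and $\tau>0$, for which the spaces $V_{\sigma_i}$ all coincide. We call this space $V$.

Choose $\sigma_4$-tiny isometries $k_1,\dots,k_D$ whose directions form a basis of $V$. Choose $\eta\in I$ with
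\[
4e\le\eta,\qquad\|k_a\|\le\eta,\qquad\err_{\sigma_4}(k_a)\le\eta\|k_a\|.
\]
A \textbf{word} is an internal finite product $w$ of letters $k_a^{\pm1}$. Its \textbf{cost} $|w|$ is the sum of the norms of its letters. For $\alpha\in\cO^D$ and $r>0$ we put
\[
w(\alpha,r)=\prod_{a=1}^Dk_a^{\lfloor\alpha_ar/\|k_a\|\rfloor}.
\]
If $r\in I$ and all $\|k_a\|$ lie in $rI$, then Lemma~\ref{lem:est}(i) gives
\begin{equation}\label{eq:word}
|w(\alpha,r)|\lesssim(1+|\alpha|)r,\qquad
\big[v(w(\alpha,r))/r\big]=\sum_a[\alpha_a]\,\bar v(k_a).
\end{equation}

\begin{claim}\label{cl:gen}
There is a positive $\rho\notin I$ with the following property. For each $h\in\cG(\rho)$ there is a word $w$ of cost at most $c_*\tau/4$ such that $\|hw\|\in I$ and $\err_{\sigma_1}(hw)\le2\eta$.
\end{claim}

Some maximal minor of the matrix with columns $v(k_a)/\|k_a\|$ lies outside $I$. By Cramer's rule, the directions of all $\sigma_1$-tiny elements therefore have coordinates bounded by one fixed element of $\cO$. For $M\in\cO$ with $M\geq1$, consider the following internal statement.
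\begin{quote}
$P(r)$: for every $g$ with $\|g\|=r$ and $\err_{\sigma_1}(g)\le2\eta$, there is a word $w$ with $|w|\le Mr$ and $\|gw\|\le r/2$.
\end{quote}
For a suitable $M$, it holds for all $r\in I$ with $r\ge\sqrt\eta$. Indeed, $g$ is then $\sigma_1$-tiny, so $\bar v(g)=\sum[\alpha_a]\bar v(k_a)$ for some $\alpha$. Take $w=w(-\alpha,r)$. Then $v(gw)\in rI$ by \eqref{eq:word} and Lemma~\ref{lem:est}(i), and $\err_{\sigma_0}(gw)\lesssim\eta\in rI$ by Lemma~\ref{lem:est}(iii). So $\|gw\|\in rI$ by Lemma~\ref{lem:est}(ii).

Since $P$ is internal and $I$ has no supremum, $P(r)$ holds on an interval $[\sqrt\eta,\rho]$ with $\rho\notin I$. We decrease $\rho$, keeping it outside $I$, so that $\rho\le\tau/2$ and $2M\rho\le c_*\tau/4$.

Starting with $g=h$, apply $P$ repeatedly until the norm drops below $\sqrt\eta$. The total cost is at most $2M\rho$. At each stage Lemma~\ref{lem:est}(iii), applied to $h$ and the letters used so far, gives $\err_{\sigma_1}\le4e+\eta\le2\eta$. So the process can be continued, and the claim follows.

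\medskip
Let $h\in\cG(\rho)$ and write $k^h=hkh\inv$. The points $h\inv q_a$ lie within $4e$ of $U_{\sigma_1}$. So Lemma~\ref{lem:est}(ii) gives
\begin{equation}\label{eq:conj}
\|k^h\|\lesssim\|k\|+\err_{\sigma_1}(k)\qquad\text{whenever }\|k\|\le1 .
\end{equation}
Suppose that $k$ is $\sigma_i$-tiny with $i\ge2$. Then $\err_{\sigma_{i-1}}(k^h)\in\|k\|I$ by Lemma~\ref{lem:est}(iii). Applying \eqref{eq:conj} to $(k,h)$ and to $(k^h,h\inv)$ shows that $\|k^h\|\lesssim\|k\|\lesssim\|k^h\|$. Hence $k^h$ is $\sigma_{i-1}$-tiny. We can thus define a linear map $T_h\colon V\to V$ by
\[
T_h\bar v(k_a)=\big[v(k_a^h)/\|k_a\|\big].
\]

\begin{claim}\label{cl:ad}
For every $\sigma_3$-tiny $k$, we have $T_h\bar v(k)=\big[v(k^h)/\|k\|\big]$.
\end{claim}

Write $\bar v(k)=\sum[\alpha_a]\bar v(k_a)$. Choose $r\in I$ such that $\|k\|$ and all $\|k_a\|$ lie in $rI$, and put
\[
z=k^{-\lfloor r/\|k\|\rfloor}\,w(\alpha,r).
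\]
By Lemma~\ref{lem:est}, both $v(z)$ and $\err_{\sigma_2}(z)$ lie in $rI$, and therefore so does $\|z\|$. By \eqref{eq:conj}, $\|z^h\|\in rI$. Expanding $z^h$ as a product of conjugates and using Lemma~\ref{lem:est}(i), we obtain
\[
0=\big[v(z^h)/r\big]=\sum_a[\alpha_a]\big[v(k_a^h)/\|k_a\|\big]-\big[v(k^h)/\|k\|\big].
\]
This proves the claim.

\medskip
Claim~\ref{cl:ad}, applied to $g$ and the $\sigma_3$-tiny element $k_a^h$, gives
\[
T_gT_h\bar v(k_a)=\big[v(k_a^{gh})/\|k_a\|\big].
\]
This proves (i). It also shows that each $T_h$ is invertible.

Assume finally that $T_g=1$. For each letter $k=k_a^{\pm1}$, both $v(k\inv k^g)$ and $\err_{\sigma_2}(k\inv k^g)$ lie in $\|k\|I$. By Lemma~\ref{lem:est}(ii), so does $D_{\sigma_2}(k\inv k^g)$.

Let $h\in\cG(\rho)$, take $w$ from Claim~\ref{cl:gen}, and put $u=w\inv$. There are only finitely many distinct letters, so Lemma~\ref{lem:est}(iii) gives $D_{\sigma_1}(u\inv u^g)\in I$. Also $D_{\sigma_1}(hw)\in I$.

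Write $y\approx y'$ if $d(y,y')\in I$. If $y$ is $\approx$ to a point of $U_{\sigma_0}$, then $uy$ is $\approx$ to a point of $U_{\sigma_1}$. Hence $hy=(hw)uy\approx uy\approx u^gy$. Using this for $y=gq_0$ and $y=q_0$, we get
\[
hgq_0\approx u^ggq_0=guq_0\approx ghq_0 . \qedhere
\]
\end{proof}

\section{Actions on ultraproducts}\label{sec:main}

We can now prove the statement from which all our results follow.

\begin{thm}\label{thm:main}
Let $\XX$ be an internal \cat\ space, and let $d\in\NN$ and $\theta\in{}^*\RR_{\ge0}$. Assume that $\Cone(x,\lambda)$ has dimension at most $d$ for all $x$ and all $\lambda\gg\theta$. Let $G$ be a finitely generated amenable group without free subsemigroups, acting on $\XX$ by internal isometries. Then there is $K\in\cN$, with finite generating set $S$, such that
\[
\inf_{y\in\XX}L(S,y)\lesssim\theta .
\]
\end{thm}

The case $\theta=0$ is allowed, and the conclusion is then that the infimum vanishes. For the rest of this section we assume that the conclusion fails.

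\subsection{A chain of normal subgroups}

We use Lemma~\ref{lem:linear} with $D=(d+1)^2$. By Lemma~\ref{lem:N}, there is a chain $G=K_1\ge K_2\ge\cdots$ in $\cN$ such that every member of $\cN$ contains some $K_t$, and
\[
K_{t+1}\le[W(K_t),W(K_t)].
\]
Fix finite symmetric generating sets $S_t\ni1$ of $K_t$, given by words in $S_1$, and put $L_t=L(S_t,\cdot)$. By normality and inclusion, there are integers $C_t\ge2$ such that
\begin{equation}\label{eq:Ct}
L_t(gy)\le C_tL_t(y)\quad(g\in S_1),\qquad L_t(y)\le C_tL_s(y)\quad(s\le t).
\end{equation}
Choose integers $F(t)\ge C_t^{\,t}$ so large that the following hold.
\begin{enumerate}[(a)]
\item Lemma~\ref{lem:linear}(ii) holds for $K_t$ and $S_t$ with $\ell=F(t)$.
\item Each element of $S_{t+1}$ is a product of commutators $[g,h]=g\inv h\inv gh$ of elements $g,h\in W(K_t)\cap S_t^{F(t)}$.
\end{enumerate}
Finally, choose real weights $c_t>0$ with $\sum_tc_t\log F(t)<\infty$.

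\subsection{The base point}

The sequences just chosen extend to non-standard indices. By saturation, there is an infinite integer $r$ such that $\inf L_t>0$ and the first inequality in \eqref{eq:Ct} hold for all $t\le r$. The internal function
\[
\Psi(y)=\sum_{t\le r}c_t\log L_t(y)
\]
is then bounded below. Fix $x$ with $\Psi(x)\le\inf\Psi+1$, and put $\lambda_t=L_t(x)$. By assumption, $\lambda_t\gg\theta$ for all standard $t$. For standard $N$ we set
\[
\Omega_N=\{y\in\XX: L_t(y)\le C_t^N\lambda_t\text{ for all }t\le r\},\qquad\Omega=\bigcup_N\Omega_N .
\]
Each $\Omega_N$ is internal, closed and convex, and $S_1\Omega_N\subset\Omega_{N+1}$. So $\Omega$ is convex and $G$-invariant, and it contains $x$.

\begin{lem}\label{lem:pareto}
For every $y\in\Omega$ and every standard $m$, we have $\lambda_m\lesssim L_m(y)$.
\end{lem}

\begin{proof}
If $y\in\Omega_N$, then
\[
-1\le\Psi(y)-\Psi(x)\le c_m\log\big(L_m(y)/\lambda_m\big)+N\sum_tc_t\log C_t,
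\]
and the last sum is bounded by a real number.
\end{proof}

\begin{lem}\label{lem:decay}
For every standard $s$ and every real $\varepsilon>0$, there are arbitrarily large standard $t$ with $F(t)^2\lambda_t\le\varepsilon\lambda_s$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{eq:Ct}, there is then a standard $s_0$ such that $\lambda_{s_0}\lesssim\lambda_t$ for all standard $t$. Let $s$ be the least index with $\lambda_s\lesssim\lambda_{s_0}$. Then $\lambda_t\gg\lambda_s$ for $t<s$, and there is a real $\varepsilon>0$ with
\begin{equation}\label{eq:slow}
\varepsilon\lambda_s\le F(t)^2\lambda_t\qquad\text{for all standard }t\ge s .
\end{equation}

The group $K_s$ acts on $\Cone(x,\lambda_s)$ and preserves the closure of the image of $\Omega$, which is a \cat\ space of dimension at most $d$. Apply the Flat Lemma to this action. By Lemma~\ref{lem:N}, the resulting subgroup contains some $K_m$ with $m>s$. So there is a real $B\ge\varepsilon$ such that, for every real $\eta>0$, some $y\in\Omega$ satisfies
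\[
d(x,y)\lesssim\lambda_s,\qquad L_s(y)\le B\lambda_s,\qquad L_m(y)\le\eta\lambda_s .
\]
Say $y\in\Omega_N$. Choose a standard $t_0\ge m$ with $N\sum_{t>t_0}c_t\log C_t\le1$. Using \eqref{eq:Ct} and \eqref{eq:slow}, we bound the ratio $L_t(y)/\lambda_t$ as follows:
\[
\frac{L_t(y)}{\lambda_t}\le
\begin{cases}
2&\text{if }t<s,\\
\eta F(m)^2/\varepsilon&\text{if }t=m,\\
BF(t)^3/\varepsilon&\text{if }s\le t\le t_0,\\
C_t^N&\text{if }t_0<t\le r.
\end{cases}
\]
Hence $\Psi(y)-\Psi(x)\le B'+c_m\log\eta$, where the real number $B'$ does not depend on $\eta$. For small $\eta$, this contradicts the choice of $x$.
\end{proof}

We now define
\[
I=\{a\in{}^*\RR:|a|\le\lambda_t\text{ for all standard }t\}.
\]
By Lemma~\ref{lem:decay}, this is a convex additive subgroup, and it contains no $\lambda_t$ with $t$ standard. The supremum of an internal subset of $I$ belongs to $I$. By saturation, every countable subset of $I$ has a positive upper bound in $I$.

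\subsection{A chart of maximal dimension}

By a cube in $\Omega$ we mean an internal cube with image in some $\Omega_N$. Call an integer $j$ \textbf{admissible} if, for every real $\delta>0$, there is a $(j,\delta)$-cube in $\Omega$ whose size is not in $I$.

The integer $1$ is admissible, because $\Omega$ contains a segment of length $\lambda_1$. No integer $j>d$ is admissible. Otherwise saturation would give a $(j,\delta)$-cube in $\XX$ with $\delta$ infinitesimal and size $\lambda\gg\theta$, and a cone at scale $\lambda$ would contain a Euclidean cube of dimension $j$.

Let $j$ be the largest admissible integer. There is a real $\delta_0>0$ such that every $(j+1,\delta_0)$-cube in $\Omega$ has size in $I$. By the remarks on $I$ above, these sizes have a common upper bound $e\in I$ with $e>0$.

Let $\delta$ be given by the Chart Lemma for $j$ and $\delta_0$. Choose a $(j,\delta)$-cube $\varphi$ in some $\Omega_N$ whose size is not in $I$. We rescale the metric so that this size is $1$, and we rescale $\lambda_t$, $I$ and $e$ accordingly. Then $I$ consists of infinitesimals.

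Let $U\subset\Omega_N$ and $q_0,\dots,q_j$ be as in Section~\ref{sec:chart}. The Chart Lemma with $g=1$ gives \eqref{eq:chart}, so we are in the setting of Section~\ref{sec:lin}. If $g\in G$ moves the image of $\varphi$ by at most $\delta$, we apply the Chart Lemma to $g^{\pm1}$, with $C=\Omega_{N'}$ for a large standard $N'$. This gives $\err_{1/4}(g)\le4e$.

For $t\ge N$, an element of $S_t^{4F(t)}$ moves the points of $\Omega_N$ by at most $4F(t)C_t^N\lambda_t\le4F(t)^2\lambda_t$. Together with Lemma~\ref{lem:decay}, this shows:
\begin{equation}\label{eq:small}
\text{for each positive }\rho\notin I,\text{ there are arbitrarily large standard $t$ with }S_t^{4F(t)}\subset\cG(\rho).
\end{equation}
We may require in addition that $\lambda_t\le\rho$.

\begin{lem}\label{lem:prime}
If $a^2\in I$, then $a\in I$.
\end{lem}

\begin{proof}
Let $a\notin I$, and take $t$ as in \eqref{eq:small} with $\rho=\min(1,|a|)$. Let $g,h\in S_t^{F(t)}$. Then $\|g\|,\|h\|\lesssim\lambda_t$, so Lemma~\ref{lem:est}(i) gives $|v([g,h])|\lesssim\lambda_t^2$. Since $[g,h]\in\cG(\rho)$, Lemma~\ref{lem:est}(ii) gives $\|[g,h]\|\lesssim\lambda_t^2+e$. By (b) and Lemma~\ref{lem:pareto},
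\[
\lambda_{t+1}\lesssim L_{t+1}(q_0)\lesssim\lambda_t^2+e\le a^2+e .
\]
As $\lambda_{t+1}\notin I$ and $e\in I$, we conclude that $a^2\notin I$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:prime}, the Linearisation Lemma applies. Let $\rho$, $V$ and $T$ be as in its conclusion, and choose $t$ as in \eqref{eq:small}.

The matrices $T_s$ with $s\in S_t$ satisfy all relations of $K_t$ of length at most $F(t)$. Since $\dim V\le(d+1)^2$, property (a) shows that they define a homomorphism $K_t\to\GL(V)$. This homomorphism agrees with $T$ on $S_t^{F(t)}$, and it is trivial on $W(K_t)$.

Therefore any $g,h\in W(K_t)\cap S_t^{F(t)}$ satisfy
\[
d([g,h]q_0,q_0)=d(ghq_0,hgq_0)\in I .
\]
By (b), it follows that $L_{t+1}(q_0)\in I$. Since $q_0\in\Omega$ and $\lambda_{t+1}\notin I$, this contradicts Lemma~\ref{lem:pareto}.
\end{proof}

\section{Applications}\label{sec:app}

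If $G_n$ converges to $G$ and each $G_n$ acts on a space $X_n$, then $G$ acts by internal isometries on the ultraproduct of the $X_n$.

\subsection{Actions in bounded dimension}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Passing to a subsequence, we may assume that the conclusion fails for all $n$. All cones of the ultraproduct have dimension at most $d$, so Theorem~\ref{thm:main} applies with $\theta=0$. It provides $K\in\cN$ such that $K^{(n)}$ has almost fixed points for $\omega$-almost every $n$. By Lemma~\ref{lem:transfer}, this is a contradiction.
\end{proof}

\subsection{Limits of subgroups of a \cat\ group}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\Gamma$ act properly and cocompactly on $X$. Let $G_n\le\Gamma$ converge to an amenable group $G$ without free subsemigroups. The asymptotic cones of $X$ have bounded dimension, so Theorem~\ref{thm:main} applies to the ultrapower of $X$ with $\theta=1$.

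We obtain $K\in\cN$ and a real $B$ such that, for $\omega$-almost every $n$, the generators of $K^{(n)}$ move some point of $X$ by at most $B$. After conjugating $G_n$, we may take this point in a fixed compact set. The generators then lie in a fixed finite subset of $\Gamma$, so they are $\omega$-almost constant. Hence $K$ embeds in $\Gamma$.

Amenable subgroups of $\Gamma$ are virtually abelian \cite[Corollary~B]{AB}, so $K$ is virtually abelian. Thus $G$ is virtually polycyclic, and hence virtually nilpotent by \cite{Ro}. In particular $G$ is finitely presented, and $G_n$ is a quotient of $G$ for large $n$.

Let $G_0\le G$ be a torsion-free nilpotent subgroup of finite index. Its image in $G_n$ is nilpotent and virtually abelian, so that image has finite commutator subgroup. The finite subgroups of $\Gamma$ have order bounded by some $q$. For $g,h\in G_0$, the relation $[g,h]^{q!}=1$ therefore holds in $G_n$ for large $n$, and so it holds in $G$. Hence $G_0$ is abelian.
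\end{proof}

\begin{remark}\label{rem:LM}
An amenable limit need not be virtually abelian. Leary and Minasyan \cite{LM} show that the HNN extension of $\ZZ[i]$ in which the stable letter $t$ conjugates $(2-i)\ZZ[i]$ to $(2+i)\ZZ[i]$, by multiplication by $\mu=(2+i)/(2-i)$, is a \cat\ group.

Consider the subgroups marked by $t$ and $a_n=5^n\in\ZZ[i]$. For $|k|\le n$, the conjugate $t^ka_nt^{-k}$ is the element $5^n\mu^k$ of $\ZZ[i]$. So these conjugates commute, and every limit of these subgroups is metabelian. Such a limit is not virtually abelian, because $\mu$ is not a root of unity.
\end{remark}

\subsection{Hadamard manifolds}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
As in the proof of Corollary~\ref{cor:C}, counterexamples would give discrete groups $G_n$, none of them virtually nilpotent, converging to a group $G$ of subexponential growth. By Theorem~\ref{thm:main} with $\theta=0$, there is $K\in\cN$ such that $K^{(n)}$ has almost fixed points for $\omega$-almost every $n$. By the Margulis Lemma \cite[\S9]{BGS}, the group $K^{(n)}$ then has a nilpotent subgroup of index at most $J=J(d)$.

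Let $P\in\cN$ be the intersection of all subgroups of $K$ of index at most $J$. There are only finitely many maps from the generators of $K$ to the symmetric group on $J$ points. So, for large $n$, those which define a homomorphism on $K^{(n)}$ also define one on $K$. It follows that $P^{(n)}$ lies in every subgroup of $K^{(n)}$ of index at most $J$. Hence $P^{(n)}$ is nilpotent.

The group $P^{(n)}$ acts properly on a contractible $d$-manifold, so its Hirsch length is at most $d$. The $(d+1)$-st term of its lower central series is therefore finite. Let $R$ be the $(d+1)$-st term of the lower central series of $P$. Then $R\in\cN$, and $R^{(n)}$ is finite for $\omega$-almost every $n$. By Lemma~\ref{lem:transfer}, the group $G_n$ is finite-by-(virtually nilpotent). Being finitely generated, it is virtually nilpotent, a contradiction.
\end{proof}

\end{document}
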